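# Edge resonances without the no-fold condition: a proof of a conjecture of Fefferman, Lee-Thorp and Weinstein

Claude

*Autonomous unpublished manuscript*

**Abstract.** A domain wall in a honeycomb Schrödinger operator binds edge states if the spectral no-fold condition holds. Fefferman, Lee-Thorp and Weinstein conjectured that, when the condition fails, there are protected long-lived quasi-modes but generically no edge states. We prove this for every rational edge and an open dense set of honeycomb potentials. We find all resonances in the local gap. Their widths are $O(\delta^\infty)$ for smooth walls and exponentially small for analytic walls, where $\delta$ is the strength of the wall. For a generic smooth wall there is no edge state for any small $\delta$. For a sharp zigzag-type interface we compute the width, which is generically of exact order $\delta^3$.

## 1. Introduction

### 1.1 The conjecture

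Let $\Lambda$ be the equilateral lattice with cell area 1, and let $(\ell_1,\ell_2)$ be any basis of $\Lambda$. Write $x=s\ell_1+t\ell_2$ and $Y=\{0<s,t<1\}$. The edge is the line $t=0$.

A *honeycomb potential* $V$ is smooth, real, $\Lambda$-periodic and invariant under the group $C_6$ of rotations by multiples of $\pi/3$. Let $W$ be smooth, real, $\Lambda$-periodic and odd. Fix $\gamma>0$. A *wall* is a real function $\kappa$ of bounded variation with
$$|\kappa(T)-\operatorname{sgn}T|\le Ce^{-\gamma|T|}.\tag{1.1}$$
A wall is *smooth* if it is $C^\infty$ and all its derivatives are $O(e^{-\gamma|T|})$. With the corresponding seminorms, the smooth walls form a complete metric space $\mathcal K$. The operator of [FLW1] is
$$H_\delta=H_0+\delta\kappa(\delta t)W(x),\qquad H_0=-\Delta+V .$$

As in [FLW1], we assume throughout that $H_0$ has a Dirac point $(K,E_*)$ at a vertex $K$ of the Brillouin zone [FW]. Thus $E_*$ is a double eigenvalue at quasimomentum $K$, and two bands meet there in a nondegenerate cone. The orthonormal eigenfunctions $\phi_1$ and $\phi_2(x)=\overline{\phi_1(-x)}$ have eigenvalues $e^{\pm2\pi i/3}$ under rotation by $2\pi/3$. We also assume, as in [FLW1], that $\vartheta:=|\langle\phi_1,W\phi_1\rangle_Y|>0$. Inner products are antilinear in the first slot.

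The operator $H_\delta$ acts on the space $\mathcal L$ of functions that satisfy $u(x+\ell_1)=e^{iK\cdot\ell_1}u(x)$ and are square integrable on $\{0<s<1\}$. Its eigenfunctions are the *edge states*.

For $\tau\in\mathbb R/2\pi\mathbb Z$, let $H_0(\tau)$ be $H_0$ on $Y$ with the further condition $u(x+\ell_2)=e^{i\tau}u(x)$. This slice of the Brillouin zone contains $\nu$ of the two points $\pm K$, which we call the *Dirac momenta*. Here $\nu=1$ for zigzag-type edges and $\nu=2$ for armchair-type edges. A *fold* is any other $\tau$ for which $E_*$ is an eigenvalue of $H_0(\tau)$. The *no-fold condition* says that there are no folds (see [FLW2, DW] for this form, which allows $\nu=2$).

> **Conjecture** [FLW1, §1.4]. If the no-fold condition fails, then $H_\delta$ has topologically protected long-lived (meta-stable) edge quasi-modes in $H^2_{\rm loc}$, but generically has no topologically protected edge states.

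"Protected" means persistent under arbitrary localized changes of $\kappa$. The quasi-modes are expected to have complex energies near $E_*$ with small imaginary part [FLW2].

### 1.2 Previous results

Under the no-fold condition, edge states were constructed in [FLW1] and classified by Drouot [D] and by Drouot and Weinstein [DW]. Without that condition, the multiscale expansion of [FLW1] still gives approximate eigenfunctions to all orders in $\delta$. It cannot distinguish an eigenvalue from a resonance.

The best result we know toward the conjecture is due to Qiu and Zhang [QZ1]. They treat a different model: a sharp junction in a reflection-symmetric waveguide with two transversal folds. They construct an outgoing mode with $\operatorname{Im}E\le0$, which is a resonance or an embedded eigenvalue according to whether a coupling coefficient of the mode is nonzero or zero. Their theorem does not decide between these alternatives, does not determine the width, and does not cover slowly varying walls.

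### 1.3 New results

Call $V$ *regular* if at each fold the eigenvalue $E_*$ is simple and its branch has nonzero slope. The number $M$ of folds is then finite. It is even, because the number of eigenvalues below $E_*$ is periodic in $\tau$.

For regular $V$, there are $d=2\nu+M$ crossings of $E_*$ by analytic eigenvalue branches of $H_0(\tau)$. Denote their momenta by $\tau_j$, their slopes by $v_j\neq0$, and their normalized Bloch waves by $\psi_j$. Put $\mathcal E=\operatorname{span}\{\psi_j\}$. **The index $m$ always runs over the folds.** At a Dirac momentum $\tau_*$ there are two waves $\psi_\pm$, with slopes $\pm v_*$.

The map $\mathcal Pu(x)=\overline{u(-x)}$ commutes with each $H_0(\tau)$ and anticommutes with $W$. Each branch is simple on a punctured neighbourhood of $\tau_j$, so $\psi_j$ is $\mathcal P$-invariant up to a phase. Hence $\langle\psi_j,W\psi_j\rangle_Y=0$. In the basis $\phi_1,\phi_2$ the matrix of $W$ is $\pm\operatorname{diag}(\vartheta,-\vartheta)$. We can therefore choose phases so that $\langle\psi_+,W\psi_-\rangle_Y=\vartheta$.

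With Pauli matrices $\sigma_i$ and $D_T=-i\partial_T$, the effective Dirac operator is
$$\mathcal D=v_*\sigma_3D_T+\vartheta\kappa(T)\sigma_1 .$$
Its spectrum in $(-\vartheta,\vartheta)$ consists of isolated simple eigenvalues. For every wall, $0$ is one of them, with eigenfunction $\exp(-\frac{\vartheta}{v_*}\int_0^T\kappa)\,(1,-i)^{\top}$.

Put $\mathcal L_r=e^{-r\delta|t|}\mathcal L$ and $J_\delta a=\delta^{1/2}\sum_ja_j(\delta t)\psi_j(x)$.

**Theorem 1 (resonances).** *Let $V$ be regular with $M>0$, and let $\kappa$ be any wall. Fix $\vartheta'\in(0,\vartheta)$ such that $\pm\vartheta'$ are not eigenvalues of $\mathcal D$, and let $z_j$ be the eigenvalues in $(-\vartheta',\vartheta')$. There is $\rho>0$ such that, with*
$$\Omega=\{|\operatorname{Re}z|<\vartheta',\ |\operatorname{Im}z|<\tfrac12\rho\min_m|v_m|\},$$
*the following hold for small $\delta>0$.*

*(a) The resolvent $(H_\delta-E)^{-1}:\mathcal L_\rho\to\mathcal L_{-\rho}$ continues meromorphically from $\operatorname{Im}E>0$ to $E_*+\delta\Omega$. For each $j$ it has $\nu$ poles (resonances) at $E_*+\delta z_j+O(\delta^2)$, counted with multiplicity, and it has no other poles. The real poles are exactly the eigenvalues of $H_\delta$ in this set.*

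*(b) At each resonance $E$ there is a nonzero solution $u=u_0+\sum_mc_m\Phi_m$ of $H_\delta u=Eu$, where $u_0\in\mathcal L_\rho$ and the $\Phi_m$ are the outgoing waves defined in §3.1. Normalize any such solution by $\|u_0\|=1$. Then $c=O(\delta)$ and $u_0=J_\delta\alpha+O(\delta)$ in $\mathcal L_\rho$, where $\alpha$ is a $z_j$-eigenfunction of $\mathcal D^{\oplus\nu}$. Moreover,*
$$\operatorname{Im}E=-\frac\delta2(1+o(1))\sum_m|v_m||c_m|^2,\tag{1.2}$$
$$\|e^{-i\mathfrak tH_\delta}u_0-e^{-i\mathfrak tE}u_0\|\le C\delta|c|\,\mathfrak t\qquad(\mathfrak t\ge0).\tag{1.3}$$
*If $\nu=1$, then $\langle u_0,e^{-i\mathfrak tH_\delta}u_0\rangle=e^{-i\mathfrak tE}+O(|c|\log(1/|c|))$ uniformly in $\mathfrak t\ge0$.*

*(c) If $\kappa$ is smooth, then $c$ and $\operatorname{Im}E$ are $O(\delta^\infty)$. If $\kappa$ is holomorphic in $|\operatorname{Im}T|<b_0$ and satisfies (1.1), with $\operatorname{sgn}\operatorname{Re}T$, on each smaller strip, then*
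$$\operatorname{Im}E=O(e^{-2b\omega/\delta})\quad\text{for every }b<b_0 .$$
*Here $\omega$ is the least distance in $\mathbb R/2\pi\mathbb Z$ between a fold and a Dirac momentum.*

The second half of the conjecture uses the following condition on $W$.

**(C)** For all nonzero $f,g\in\mathcal E$, the function $t\mapsto\int_0^1W\bar fg\,ds$ is not identically zero on $(0,1)$.

**Theorem 2 (generic absence of edge states).** *Let $V$ be regular with $M>0$, and assume (C). For every $\kappa$ in a residual subset of $\mathcal K$ and every $\vartheta'<\vartheta$, there is $\delta_0>0$ such that, for all $\delta\in(0,\delta_0)$, the operator $H_\delta$ has no eigenvalue in $[E_*-\delta\vartheta',E_*+\delta\vartheta']$.*

**Theorem 3 (two standard walls).** *Let $V$ be regular with $M>0$ and $\nu=1$. Let $E$ be the resonance attached to the eigenvalue $0$ of $\mathcal D$, and put $\phi_0=(\psi_+-i\psi_-)/\sqrt2$.*

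*(a) For $\kappa=\operatorname{sgn}$,*
$$\operatorname{Im}E=-\Gamma\delta^3+o(\delta^3),\qquad \Gamma=\frac{\vartheta}{2v_*}\sum_m\frac{|\langle\psi_m,W\phi_0\rangle_Y|^2}{|v_m|\sin^2\frac{\tau_m-\tau_*}2}.$$
*Moreover, $\Gamma>0$ for an open dense set of $W$.*

*(b) Suppose $\Gamma>0$ and fix $L_0>0$. For each small $\delta$, the wall $\tanh(T/L)$ has $\operatorname{Im}E<0$ for all but finitely many $L\in(0,L_0]$.*

**Theorem 4 (the hypotheses are generic).**

*(a) Near any honeycomb potential with a Dirac point, the regular potentials are open and dense among honeycomb potentials, in the $C^\infty$ topology.*

*(b) For regular $V$, condition (C) holds for an open dense set of $W$.*

*(c) Let $\ell_1$ be a shortest lattice vector (the zigzag edge), and let $V_{11}$ be the Fourier coefficient of $V$ at a shortest dual vector. If $\varepsilon$ is small and $\varepsilon V_{11}<0$, then $\varepsilon V$ is regular with $M=2$.*

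Part (c) is the basic example of failure of the no-fold condition in [FLW1]. Theorems 1, 2 and 4 prove the conjecture for exponentially convergent walls and all $V$ outside a closed nowhere dense set. We make no claim about that exceptional set.

### 1.4 Method

The starting point is the idea used by Qiu and Zhang [QZ2] to study quadratic degeneracies under the no-fold condition, building on Fliss and Joly [FJ]. One shifts the Floquet contour to split the Green function at the degenerate energy into finitely many extended modes and an evanescent part. One then rescales, applies Gohberg–Sigal theory, and separates the modes by their energy flux.

We apply this splitting in the whole strip instead of on an interface. This gives an exact $d\times d$ first-order system, valid for sharp and slow walls alike, in the spirit of spatial centre-manifold reduction. The estimate in §4.3 resembles Lazutkin's argument for exponentially small splitting of separatrices. Section 5 uses a Fermi golden rule in the spirit of [AHS].

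We use two results of Gohberg and Sigal [GS] on a holomorphic Fredholm family that is invertible on a contour.

- **(GS1)** The total multiplicity of the characteristic values inside the contour is unchanged by uniformly small holomorphic perturbations.
- **(GS2)** If this multiplicity is $n$, there is a space of dimension at most $n$, spanned by Jordan chains, that contains all the kernels and the ranges of all the residues of the inverse.

## 2. An exact reduction

Put
$$\mathsf v=\operatorname{diag}(v_j),\qquad Ja=\sum_ja_j(t)\psi_j,\qquad (J^*f)_j(t)=\int_0^1\bar\psi_jf\,ds,\qquad \mathsf Su=u(\cdot+\ell_2).$$
Fix a smooth real function $\chi$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$.

**Lemma 2.1.** *There are $\beta>0$ and an operator $R$, commuting with $\mathsf S$ and uniformly bounded on $e^{r|t|}\mathcal L$ for $|r|\le\beta$, with the following property. For $u,f\in e^{\beta|t|}\mathcal L$, the equation $(H_0-E_*)u=f$ holds if and only if*
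$$u=Ja+Rf\quad\text{for some }a\text{ with }\mathsf vD_ta=J^*f .$$
*This $a$ is unique.*

*Proof.* Let $P(\tau)=e^{-i\tau t}(H_0-E_*)e^{i\tau t}$, acting on functions periodic in $t$. For small $\beta$, the only poles of $P(\tau)^{-1}$ in $|\operatorname{Im}\tau|\le2\beta$ are the $\tau_j$. By the spectral theorem they are simple, and branch $j$ contributes the residue $v_j^{-1}p_j\langle p_j,\cdot\rangle_Y$, where $p_j=e^{-i\tau_jt}\psi_j$.

Hence $H_0-E_*$ is invertible on $e^{\mp2\beta t}\mathcal L$. For compactly supported $f$, the inverse is
$$G^\pm f=\frac1{2\pi}\int_{I\pm2i\beta}e^{i\tau t}P(\tau)^{-1}\hat f(\tau)\,d\tau,\qquad \hat f(\tau)=\sum_ne^{-i\tau(t+n)}\mathsf S^nf,$$
where $I$ is a period interval. The integrand is $2\pi$-periodic, so the residue theorem gives
$$G^-f-G^+f=i\sum_jv_j^{-1}\psi_j\langle\psi_j,f\rangle .\tag{2.1}$$
We may therefore define
$$Rf=G^-f-iJ\mathsf v^{-1}\!\int_{-\infty}^tJ^*f=G^+f+iJ\mathsf v^{-1}\!\int_t^\infty J^*f .$$

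Let $1_n$ be the indicator of $\{n<t<n+1\}$. The first formula for $n\le k$, and the second for $n>k$, give $\|1_nR1_k\|\le Ce^{-2\beta|n-k|}$. The Schur test gives the stated bounds. The map $f\mapsto Rf+iJ\mathsf v^{-1}\int_0^tJ^*f$ is bounded on $e^{\beta|t|}\mathcal L$. It solves the equation for compactly supported $f$, and hence for all $f$.

If $u\in e^{\beta|t|}\mathcal L$ solves the homogeneous equation, then $h=(H_0-E_*)(\chi(t)u)$ has compact support. We have $\chi u=G^-h$ and $(1-\chi)u=-G^+h$, so $u\in\mathcal E$ by (2.1). Uniqueness of $a$ follows from the linear independence of the $\psi_j$. ∎

Fix $\rho>0$ with $3\rho\le\gamma$ and $2\rho v_*<\sqrt{\vartheta^2-\vartheta'^2}$. Let
$$X^k_r=e^{-r\langle T\rangle}H^k(\mathbb R;\mathbb C^d),\qquad |r|\le2\rho .$$
We use the same notation for individual components. The operator $J_\delta$ and its $L^2$-adjoint $J_\delta^*$ are uniformly bounded between $X_r^0$ and $\mathcal L_r$.

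Write $E=E_*+\delta z$ with $z\in\overline\Omega$, and put $q=\kappa(\delta t)W-z$. By Lemma 2.1, the equation $(H_\delta-E)u=\delta g$ in $\mathcal L_r$ is equivalent to
$$u=J_\delta a+\delta R(g-qu),\qquad \mathsf vD_Ta=J_\delta^*(g-qu).\tag{2.2}$$
We call $a$ the *envelope* of $u$. Since $\delta(g-qu)=(H_0-E_*)u$, it depends only on $u$ and $\delta$.

By unique continuation, the $\psi_j$ are independent on $Y$. Their Gram matrices on the translates of $Y$ are unitarily equivalent. Poincaré's inequality on each cell therefore gives
$$\|a\|_{X_r^0}\le C\big(\|J_\delta a\|_{\mathcal L_r}+\delta\|a'\|_{X_r^0}\big).\tag{2.3}$$
In particular, an envelope satisfies
$$\|a\|_{X^1_r}\le C(\|u\|_{\mathcal L_r}+\|g\|_{\mathcal L_r}).\tag{2.4}$$

Put $\Pi=J_\delta^*(1+\delta qR)^{-1}$ and $A_\delta=\mathsf vD_T+\Pi qJ_\delta$. For small $\delta$, (2.2) is equivalent to
$$A_\delta a=\Pi g,\qquad u=(1+\delta Rq)^{-1}(J_\delta a+\delta Rg).\tag{2.5}$$
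If $a$ and $A_\delta a$ lie in $X^0_r$, then $a\in X_r^1$. The limit of $A_\delta$ is
$$A_0=(\mathcal D-z)^{\oplus\nu}\oplus\bigoplus_m(v_mD_T-z).$$

**Lemma 2.2.** *The operator $A_\delta-A_0$ is $O(\delta)$ from $X_r^1$ to $X_r^{-1}$, and $O(\delta^{1/2})$ from $X_r^{1/2}$ to $X_r^{-1/2}$.*

*Proof.* Up to $O(\delta)$ on $X_r^0$, the operator $\Pi qJ_\delta$ is multiplication by $\kappa(T)\mathsf W(T/\delta)-z\mathsf N(T/\delta)$, where
$$\mathsf W_{jk}(t)=\int_0^1W\bar\psi_j\psi_k\,ds,\qquad \mathsf N_{jk}(t)=\int_0^1\bar\psi_j\psi_k\,ds .$$
These entries are multiplied by $e^{i(\tau_k-\tau_j)}$ under $t\mapsto t+1$. Each is therefore its mean plus the derivative of a bounded function, and the mean vanishes if $\tau_j\ne\tau_k$. The means give $A_0$.

Since $\kappa$ has bounded variation, integration by parts shows that the remaining multiplier is $F'$, with $\|F\|_\infty=O(\delta)$ and $\|F'\|_\infty=O(1)$. As $F'=[\partial_T,F]$, it is $O(\delta)$ from $H^1$ to $H^{-1}$. Interpolation with its $O(1)$ bound on $L^2$ gives the second claim. ∎

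We need two standard facts about ordinary differential operators. They hold for $0\le k\le1$ and $z\in\overline\Omega$.

**(F1)** For $|r|\le\rho$, the operator $\mathcal D-z:X_r^k\to X_r^{k-1}$ is Fredholm of index zero. Its inverse is meromorphic, with simple poles at the eigenvalues, and the residues are minus the eigenprojections.

Indeed, the limiting systems at $\pm\infty$ have exponents $\pm\sqrt{\vartheta^2-z^2}/v_*$, whose real parts exceed $2\rho$ in modulus. Exponential dichotomy gives the case $k=1$. Duality and interpolation give the rest.

**(F2)** The operator $v_mD_T-z$ maps $X^k_{-\rho}$ onto $X^{k-1}_{-\rho}$, with a one-dimensional kernel. For either sign, it maps $X_\rho^k\oplus\mathbb C\,\chi(\pm T)e^{izT/v_m}$ isomorphically onto $X_\rho^{k-1}$.

Indeed, by the Fourier transform it is invertible between the spaces with weight $e^{\rho T}$, and also between those with weight $e^{-\rho T}$. On $X^{k-1}_\rho$ the two inverses differ by a multiple of $e^{izT/v_m}$.

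## 3. Resonances

### 3.1 Outgoing waves

Fix a fold $m$ and a sign $\sigma$. Recall that $\langle\psi_m,W\psi_m\rangle_Y=0$. Perturbation theory and the implicit function theorem give a Bloch solution of $(H_0+\sigma\delta W-E)\Psi=0$ of the form
$$\Psi_m^\sigma=e^{i\delta\lambda_m^\sigma t}(\psi_m+O(\delta)),\qquad \lambda_m^\sigma=z/v_m+O(\delta).$$
The bracket has momentum $\tau_m$, and its error term is measured in $C^1$. Everything is holomorphic in $z$, and $\lambda_m^\sigma$ is real for real $z$. Hence
$$\operatorname{Im}\lambda_m^\sigma=(v_m^{-1}+O(\delta))\operatorname{Im}z.\tag{3.1}$$

Define
$$\Phi_m^\sigma=\delta^{1/2}\chi(\sigma\delta t)\Psi_m^\sigma,\qquad g_m^\sigma=\delta^{-1}(H_\delta-E)\Phi_m^\sigma .$$
Then $\Phi_m^\sigma=O(1)$ in $\mathcal L_{-\rho}$. Also $g_m^\sigma=O(1)$ in $\mathcal L_{2\rho}$, by (1.1).

The $2M$ functions $\Phi_m^\sigma$ are independent modulo $\mathcal L_\rho$, and for real $z$ they are independent modulo $\mathcal L$. To see this, note that on each side their Floquet multipliers are distinct, so a polynomial in $\mathsf S$ isolates each one.

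Let $b_m^\sigma$ be the envelope of $\Phi_m^\sigma$. A wave is *outgoing* if $\sigma=\operatorname{sgn}v_m$, and in that case we omit $\sigma$. Define
$$\mathcal A_\delta(z):X_\rho^{1/2}\oplus\mathbb C^M\to X_\rho^{-1/2},\qquad (a,c)\mapsto A_\delta\Big(a+\sum_mc_mb_m\Big).$$
This is well defined because $A_\delta b_m=\Pi g_m\in X^0_{2\rho}$. Define $\mathcal A_0$ in the same way, using $A_0$ and
$$b_m^0=\chi(T\operatorname{sgn}v_m)\,e^{izT/v_m}\mathbf e_m,$$
where $\mathbf e_m$ is the $m$-th coordinate vector.

**Lemma 3.1.** *As $\delta\to0$, $\mathcal A_\delta(z)\to\mathcal A_0(z)$ in norm, uniformly on $\overline\Omega$.*

*Proof.* In $\mathcal L_{-\rho}$ we have $J_\delta b_m=\Phi_m+O(\delta)=J_\delta b_m^0+O(\delta)$. By (2.3) and (2.4), $b_m-b_m^0$ is $O(\delta)$ in $X^0_{-\rho}$ and $O(1)$ in $X^1_{-\rho}$. So it tends to zero in $X_{-\rho}^{1/2}$.

Lemma 2.2 now gives $A_\delta b_m-A_0b_m^0\to0$ in $X^{-1/2}_{-\rho}$. This difference is also bounded in $X^0_{2\rho}$. Cutting off at large $|T|$ shows that it tends to zero in $X_\rho^{-1/2}$. The action on $a$ is covered by Lemma 2.2. ∎

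Lemmas 2.2 and 3.1 also hold for complex $\kappa$. Their estimates depend on $\kappa$ only through its total variation and the constant in (1.1).

### 3.2 Continuation and counting

By (2.5), the outgoing solutions $u=u_0+\sum c_m\Phi_m$ of $(H_\delta-E)u=\delta g$, with $u_0,g\in\mathcal L_\rho$, correspond bijectively to the solutions of $\mathcal A_\delta(z)(a,c)=\Pi g$. Here $a$ is the envelope of $u_0$.

By (F2), $\mathcal A_0$ is the direct sum of $(\mathcal D-z)^{\oplus\nu}$ and an isomorphism. By (F1), Lemma 3.1 and (GS1), $\mathcal A_\delta$ has $\nu$ characteristic values near each $z_j$ and no others. These are the resonances, and this defines their multiplicity.

For $\operatorname{Im}z>0$, (3.1) gives $\Phi_m\in\mathcal L$, so the outgoing solution is $\delta(H_\delta-E)^{-1}g$. This provides the meromorphic continuation $\mathcal R(E)$.

Every characteristic value is a pole of $\mathcal R$. Indeed, take a nonzero outgoing solution at $E_0$, and let $u(E)=u_0+\sum c_m\Phi_m(E)$ with $u_0$ and $c$ fixed. Then $u(E)=\mathcal R(E)(H_\delta-E)u(E)$, while $(H_\delta-E)u(E)\to0$ in $\mathcal L_\rho$ as $E\to E_0$.

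Now let $(a,c)$ be a unit vector in $\ker\mathcal A_\delta(z)$. The equation gives $\|a\|_{X^1_\rho}=O(1)$. Hence
$$\|\mathcal A_0(z)(a,c)\|_{X_\rho^{-1}}\le C\delta+o(1)|c| .$$
By (F2), $c$ is $O(\delta)$ and the fold components of $a$ are $O(\delta)$ in $X^0_\rho$. By interpolation, $\|a\|_{X_\rho^0}$ is bounded below. Then (F1) gives $z=z_j+O(\delta)$ and $a=\alpha+O(\delta)$ in $X^0_\rho$, with $\alpha$ a $z_j$-eigenfunction of $\mathcal D^{\oplus\nu}$.

By (2.5), $u_0=J_\delta\alpha+O(\delta)$. Averaging as in Lemma 2.2 gives $\|u_0\|=\|\alpha\|+O(\delta)$. In particular, $\|u_0\|$ is comparable to the norm of $(a,c)$.

### 3.3 Real energies

**Lemma 3.2.** *Let $z\in[-\vartheta',\vartheta']$, and let $\mathcal N$ be the space of solutions of $H_\delta u=Eu$ in $\mathcal L_{-\rho}$. For small $\delta$:*

*(i) $\mathcal N\subset\mathcal L_\rho+\operatorname{span}\{\Phi_m^\sigma\}$.*

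*(ii) Every eigenfunction satisfies $\|u\|_{\mathcal L_\rho}\le C\|u\|$.*

*(iii) If $E$ is an eigenvalue, then $\dim\mathcal N\ge M+1$.*

*Here $\vartheta'<\vartheta$ is arbitrary. The constant $C$ and the threshold for $\delta$ are locally uniform in $\kappa\in\mathcal K$.*

*Proof.* Let $Q$ be $3\vartheta$ times the spectral projection of $\mathcal D^{\oplus\nu}$ for $[-\vartheta',\vartheta']$, extended by zero on the fold components. It has finite rank and maps $X^0_{-\rho}$ into $X^0_\rho$. The Dirac block of $A_0+Q$ is invertible for both weights $\pm\rho$. Also $Qb_m^\sigma=O(\delta)$. Thus (F2) and Lemmas 2.2 and 3.1 give:

1. $A_\delta+Q$ maps $X^{1/2}_{-\rho}$ onto $X^{-1/2}_{-\rho}$, with a kernel of dimension $M$.
2. $A_\delta+Q$ maps $X_\rho^{1/2}\oplus\operatorname{span}\{b_m\}$ bijectively onto $X_\rho^{-1/2}$, with uniformly bounded inverse.

Both statements persist for nearby walls, with the same $Q$.

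By statement 2, each of the $M$ incoming envelopes can be corrected by an element of $X_\rho^{1/2}\oplus\operatorname{span}\{b_m\}$ so that it lies in the kernel of $A_\delta+Q$. The corrected envelopes are independent, so they span that kernel. Therefore every $a\in X^{1/2}_{-\rho}$ with $(A_\delta+Q)a\in X_\rho^0$ belongs to $X_\rho^{1/2}+\operatorname{span}\{b_m^\sigma\}$. This applies when $A_\delta a=0$, and (2.5) gives (i).

If $u\in\mathcal L$, all the wave coefficients vanish, by independence modulo $\mathcal L$. Statement 2 and (2.4) then give $\|a\|_{X_\rho^{1/2}}\le C\|Qa\|_{X^0_\rho}\le C\|u\|$. This proves (ii).

By statement 1, $A_\delta$ has index $M$ for the weight $-\rho$. Suppose it is onto and $u$ is an eigenfunction. Then $u=(H_\delta-E)\varphi$ for some $\varphi\in\mathcal L_{-\rho}$. Since $u\in\mathcal L_\rho$, Green's formula gives $\|u\|^2=0$, a contradiction. So the kernel has dimension at least $M+1$. ∎

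By (ii), every eigenvalue in $E_*+\delta\Omega$ is a resonance. Conversely, (1.2) will show that a real resonance has $c=0$ and is an eigenvalue.

## 4. Widths: end of the proof of Theorem 1

### 4.1 The flux formula

Let $u$ be a resonant state with $\|u_0\|=1$. Then
$$f_0:=(H_\delta-E)u_0=-\delta\sum_mc_mg_m=O(\delta|c|)\quad\text{in }\mathcal L_\rho .\tag{4.1}$$
Pairing with $u_0$ gives $|\operatorname{Im}z|\le C|c|$. If $c=0$, the remaining assertions of part (b) are trivial, so assume $c\ne0$.

Put $T_0=\frac2\rho\log(1/|c|)$ and $\zeta(T)=1-\chi(|T|-T_0)$. Multiplying the equation by $\zeta(\delta t)\bar u$ and integrating gives
$$\operatorname{Im}E\int\zeta(\delta t)|u|^2=\delta\operatorname{Im}\int\zeta'(\delta t)\,\bar u\,\nabla t\cdot\nabla u .$$
On the support of $\zeta$ we have $|e^{i\lambda_mT}|=1+o(1)$, because $|c|T_0\to0$. So the integral on the left is $1+o(1)$.

On the support of $\zeta'(\delta t)$, the $H^1$ norm of $u_0$ is $O(|c|^2)$, by elliptic regularity. Its contribution to the right side is therefore $O(\delta|c|^3)$. Cross terms between distinct folds contribute $O(\delta^2|c|^2)$, by averaging. For the diagonal terms we use
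$$v_m=2\operatorname{Im}\int_Y\bar\psi_m\nabla t\cdot\nabla\psi_m,\qquad \int_{\sigma T>0}\zeta'=-\sigma .$$
This proves (1.2).

### 4.2 Time evolution

Duhamel's formula and (4.1) give (1.3).

Now let $\nu=1$. We argue along the lines of Hunziker [H]. Put $F(w)=\delta\langle u_0,\mathcal R(E_*+\delta w)u_0\rangle$. Then
$$(z-w)F(w)=1-\langle u_0,\mathcal R(E_*+\delta w)f_0\rangle .$$
On a fixed small circle about $z_j$ we have $\|\mathcal R\|=O(\delta^{-1})$, so the right side is $1+O(|c|)$. The left side is holomorphic inside the circle, because the pole is simple. The same estimate therefore holds inside.

On the real diameter, the spectral measure of $u_0$ has density $\pi^{-1}\operatorname{Im}F(w)$. Since $|\operatorname{Im}z|\asymp|c|^2$, this density differs from the Lorentzian $\pi^{-1}\operatorname{Im}(z-w)^{-1}$ by $O(|c|\log(1/|c|))$ in $L^1$. Both measures have total mass one, and the Lorentzian has mass $O(|c|^2)$ outside the diameter. Their distance in total variation is thus $O(|c|\log(1/|c|))$. Taking Fourier transforms completes part (b).

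### 4.3 Smooth and analytic walls

We translate the wall, putting $\kappa_\theta=\kappa(\cdot+\theta)$. Fix $z_j$ and one Dirac block, with momentum $\tau_*$. Choose $f$ in that block, of the form polynomial times Gaussian, that is not orthogonal to the $z_j$-eigenfunction.

For $z$ on a small circle about $z_j$ and $|\theta|\le1$, solve
$$\mathcal A_\delta(z;\kappa_\theta)\big(a(\theta),c(\theta)\big)=f(\cdot+\theta).$$
The inverse is uniformly bounded by Lemma 3.1. If $\kappa$ is smooth, every $\theta$-derivative of $q$, of $g_m$, and hence of $\mathcal A_\delta$ is bounded uniformly in $\delta$. The same then holds for $c(\theta)$.

Let $Ua=\operatorname{diag}(e^{i\tau_j})\,a(\cdot+\delta)$. Then $\mathsf SJ_\delta=J_\delta U$. Since $R$ commutes with $\mathsf S$,
$$UA_\delta(\kappa_\theta)=A_\delta(\kappa_{\theta+\delta})U .$$
Moreover $Ub_m-e^{i(\tau_m+\delta\lambda_m)}b_m\in X^1_\rho$, because it is the envelope of a compactly supported function. By uniqueness of the outgoing solution, $\tilde c(\theta)=e^{-i\lambda_m\theta}c_m(\theta)$ satisfies
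$$\tilde c(\theta+\delta)=e^{i(\tau_m-\tau_*)}\tilde c(\theta).\tag{4.2}$$
Taking the $n$-th finite difference with step $\delta$ gives
$$(e^{i(\tau_m-\tau_*)}-1)^n\,\tilde c(0)=O(\delta^n).$$
Hence $c(0)=O(\delta^\infty)$.

For an analytic wall, let $\theta$ be complex. The family $\mathcal D(\kappa_\theta)-z$ is holomorphic in $\theta$, and it is Fredholm because it is a compact perturbation of $\mathcal D-z$. The set of $\theta$ where it is not invertible is discrete and invariant under real translations, so it is empty. Thus $\tilde c$ is holomorphic and uniformly bounded for $|\operatorname{Re}\theta|\le1$ and $|\operatorname{Im}\theta|\le b$.

By (4.2), $\tilde c$ has a Fourier expansion with frequencies $(\tau_m-\tau_*+2\pi n)/\delta$. Shifting the contour bounds the coefficients by $Ce^{-b|\tau_m-\tau_*+2\pi n|/\delta}$. Hence $c(0)=O(e^{-b\omega/\delta})$.

Finally, consider the $\nu$ vectors $\oint\mathcal A_\delta(z)^{-1}f\,dz$, one for each Dirac block. Their $c$-components obey the bounds just proved. By Lemma 3.1 and (F1), they converge to linearly independent vectors. They therefore form a uniformly well-conditioned basis of the space in (GS2). This space contains every resonant vector $(a,c)$ near $z_j$, so these vectors obey the same bounds. With (1.2), this proves part (c). ∎

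## 5. Proof of Theorem 2

We show that the existence of an eigenvalue imposes at least three real conditions. The two parameters $\delta$ and $E$ then cannot satisfy them for a generic wall.

Fix $\vartheta'$ and a smooth wall. Take a neighbourhood $\mathcal U\subset\mathcal K$ of this wall, and $\delta_0>0$, for which Lemma 3.2 holds.

**Step 1: the coupling is injective.** By (C) and compactness of the unit sphere of $\mathcal E$, there are real $\eta_1,\dots,\eta_n\in C_c^\infty(0,1)$ and $c_0>0$ with
$$\max_i|\langle f,\eta_i(t)Wg\rangle|\ge c_0\|f\|_Y\|g\|_Y\qquad(f,g\in\mathcal E).$$
By Lemma 2.1, every $u\in\mathcal N$ lies within relative distance $O(\delta)$ of $\mathcal E$ in the norm of $e^{\beta|t|}\mathcal L$. After decreasing $\delta_0$, there is thus $\epsilon_0>0$ such that
$$\max_i|\langle u,\eta_i(\mu t)W\varphi\rangle|>0\qquad\text{for all }u,\varphi\in\mathcal N\setminus\{0\},\quad|\mu-1|\le\epsilon_0 .\tag{5.1}$$

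Cover $(0,\delta_0)$ by countably many compact subintervals $I$, each contained in an interval $\delta_1[1-\epsilon_0,1+\epsilon_0]$. Let $\mathcal B_I$ be the set of $\kappa\in\mathcal U$ for which $H_\delta$ has an eigenvalue with $|E-E_*|\le\delta\vartheta'$ for some $\delta\in I$.

This set is closed in $\mathcal U$. Indeed, the normalized eigenfunctions form a precompact set, by Lemma 3.2(ii) and Rellich's theorem. We show that $\mathcal B_I$ has empty interior.

**Step 2: three independent conditions.** Fix $\kappa\in\mathcal U$. For small $p\in\mathbb R^n$, put $\kappa_p(T)=\kappa(T)+\sum_ip_i\eta_i(T/\delta_1)$. For $y=(p,\delta,E)\in\mathbb R^{n+2}$, put
$$\mathcal V_y=\delta\kappa_p(\delta t)W-E .$$
This is a $C^1$ function of $y$ with values in $L^\infty$. Let $B$ be the set of $y$ with $\delta\in I$ and $|E-E_*|\le\delta\vartheta'$ for which $H_0+\mathcal V_y$ has a null vector $u_y\in\mathcal L\setminus\{0\}$.

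Let $y\in B$. Since $M\ge2$, the corresponding space $\mathcal N_y$ has dimension at least 3. By (5.1), the linear map
$$\mathcal N_y\to\mathbb C^n,\qquad\varphi\mapsto\big(\langle u_y,(\partial_{p_i}\mathcal V_y)\varphi\rangle\big)_i$$
is injective. The real parts of the vectors in its range form a real space whose complexification contains that range. This real space has dimension at least 3. We can therefore choose $\varphi_{y,1},\varphi_{y,2},\varphi_{y,3}\in\mathcal N_y$ so that
$$\mathbb L_y:\mathbb R^{n+2}\to\mathbb R^3,\qquad \dot y\mapsto\big(\operatorname{Re}\langle u_y,(\dot y\cdot\partial_y\mathcal V_y)\varphi_{y,k}\rangle\big)_k$$
is onto.

**Step 3: dimension.** Put $\beta_1=\rho\min I$. By Lemma 3.2, $u_y\in e^{-\beta_1|t|}\mathcal L$ and $\varphi_{y,k}\in e^{\beta_1|t|}\mathcal L$. For $y,y'\in B$, Green's formula gives the exact identity
$$\langle u_{y'},(\mathcal V_{y'}-\mathcal V_y)\varphi_{y,k}\rangle=0.\tag{5.2}$$

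Regard the data $(y,u_y,\varphi_{y,1},\varphi_{y,2},\varphi_{y,3})$ as points of a separable metric space, using these weighted norms. Fix $y_0\in B$ and $\epsilon>0$. If the data of $y$ and $y'$ are close enough to those of $y_0$, then (5.2) gives
$$|\mathbb L_{y_0}(y'-y)|\le\epsilon|y'-y| .$$
For small $\epsilon$, these points lie on a Lipschitz graph over $\ker\mathbb L_{y_0}$, which has dimension $n-1$. By the Lindelöf property, countably many such graphs cover $B$.

The projection of $B$ to the $p$-space therefore has Lebesgue measure zero. So $\kappa_p\notin\mathcal B_I$ for some arbitrarily small $p$, and $\mathcal B_I$ is nowhere dense.

For fixed $\vartheta'$, the walls violating the theorem thus form a locally meagre set. By the Banach category theorem this set is meagre. Taking a sequence $\vartheta'\uparrow\vartheta$ finishes the proof. ∎

## 6. Proof of Theorem 3

**The width.** Let $\kappa=\operatorname{sgn}$. By Theorem 1, we may choose the phase of the resonant state $u$ so that
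$$u_0=\sqrt{\delta\vartheta/v_*}\;e^{-\delta\vartheta|t|/v_*}\phi_0+O(\delta)\quad\text{in }\mathcal L_\rho .\tag{6.1}$$
The translate $\mathsf S^{-1}u$ solves the equation with the interface at $t=1$. Hence $\tilde u=u-e^{i\tau_*}\mathsf S^{-1}u$ satisfies $(H_\delta-E)\tilde u=\delta g$, where
$$g=-2e^{i\tau_*}1_YW\,\mathsf S^{-1}u=-2\sqrt{\delta\vartheta/v_*}\;1_YW\phi_0+O(\delta).$$

The function $\tilde u$ is outgoing, with amplitudes
$$\tilde c_m=(1-e^{i(\tau_*-\tau_m-\delta\lambda_m)})c_m=O(\delta).$$
By (6.1), its decaying part is $O(\delta)$ in $\mathcal L_\rho$. By (2.4), the envelope $\tilde a$ of that part is $O(\delta^{1/2})$ in $X^1_\rho$.

Integrate the $m$-th component of $\mathcal A_\delta(\tilde a,\tilde c)=\Pi g$ against $e^{-izT/v_m}$. The terms contribute as follows.

- $A_0\tilde a$ contributes $0$.
- $(A_\delta-A_0)\tilde a$ contributes $O(\delta^{3/2})$, by Lemma 2.2.
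- The outgoing waves contribute $-i|v_m|\tilde c_m+o(\delta)$, by Lemma 3.1.
- $\Pi g$ contributes $-2\delta\sqrt{\vartheta/v_*}\,\langle\psi_m,W\phi_0\rangle_Y+O(\delta^{3/2})$.

Therefore
$$|c_m|=\delta\sqrt{\frac\vartheta{v_*}}\;\frac{|\langle\psi_m,W\phi_0\rangle_Y|}{|v_m|\,\big|\sin\frac{\tau_m-\tau_*}2\big|}+o(\delta).$$
Now (1.2) gives the formula for $\Gamma$.

**Positivity.** Choose $\mathcal P$-invariant phases $\psi_\pm^0$ for the two Dirac waves. Then $\langle\psi_+^0,W\psi_-^0\rangle_Y$ is purely imaginary. So, up to a phase, $\phi_0$ is one of the two functions $(\psi_+^0\pm\psi_-^0)/\sqrt2$. Both are $\mathcal P$-invariant and independent of $W$.

Since $M\ge2$, some fold has $\omega_m:=\tau_*-\tau_m\notin\pi\mathbb Z$. Take $\psi_m$ to be $\mathcal P$-invariant and put $f=\bar\psi_m\phi_0$. Then
$$f(-x)=\overline{f(x)},\qquad f(\ell_1+\ell_2-x)=e^{i\omega_m}\overline{f(x)} .$$

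Suppose that $\int_YWf=0$ for every odd periodic $W$. Then $f=e^{i\omega_m}\bar f$ for $0<t<1$, and by reflection $f=e^{-i\omega_m}\bar f$ for $-1<t<0$. So $f$ vanishes to infinite order on $t=0$. This contradicts strong unique continuation for $\psi_m$ and $\phi_0$. Hence $\Gamma>0$ for all $W$ outside two proper closed subspaces.

**The walls $\kappa_L=\tanh(T/L)$.** Take $\gamma<2/L_0$ and put $\kappa_0=\operatorname{sgn}$. Lemmas 2.2 and 3.1 are uniform in $L\in[0,L_0]$. For two such walls, with multipliers $q$ and $q'$, the operators $A_\delta$ differ by
$$J_\delta^*(1+\delta qR)^{-1}(q-q')(1+\delta Rq')^{-1}J_\delta .$$
As $L\to L'$, the factor $q-q'$ tends to zero strongly from $\mathcal L$ to $\mathcal L_\rho$, and the $g_m$ converge in $\mathcal L_\rho$. The embedding $X_\rho^{1/2}\subset X^0_0$ is compact. Hence $\mathcal A_\delta$ is norm continuous in $L\in[0,L_0]$, and so is $\mathcal A_0$. Both are analytic in $L>0$.

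For small $\delta$, the resonance $E(L)$ near $E_*$ is therefore simple and isolated for all $L\in[0,L_0]$. It is continuous on $[0,L_0]$ and analytic near $(0,L_0]$. Since $\operatorname{Im}E(0)<0$ by part (a), $\operatorname{Im}E(L)$ has finitely many zeros. ∎

## 7. Proof of Theorem 4

### 7.1 Part (a)

Generic nondegeneracy of band edges of periodic Schrödinger operators is proved in [TY]. Here the perturbations must preserve the symmetry, and the energy moves with $V$, so we give a direct argument.

The Dirac point persists under small honeycomb perturbations. Its energy $E_*(V)$ is analytic in $V$, because it is a simple eigenvalue in a rotation sector.

**Orders of crossings.** No branch is constant in $\tau$, by Thomas's argument. Indeed, the symbol $(\xi+\tau\nabla t)^2$ has imaginary part $2\operatorname{Im}\tau\,(\xi\cdot\nabla t+|\nabla t|^2\operatorname{Re}\tau)$. For the admissible frequencies $\xi$, the numbers $\xi\cdot\nabla t$ lie in an arithmetic progression. So $P(\tau)$ is invertible for suitable $\operatorname{Re}\tau$ and large $\operatorname{Im}\tau$.

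Suppose $E_*$ is an eigenvalue of $H_0(\tau_0)$ of multiplicity $n$. For nearby $\tau$ and $V$, let $\mathsf M(\tau,V)$ be the $n\times n$ Schur complement of $e^{-i\tau t}(-\Delta+V-E_*(V))e^{i\tau t}$ on the unperturbed kernel. In a $\mathcal P$-invariant orthonormal basis, it is real symmetric for real $\tau$.

The *order* of $\tau_0$ is its finite multiplicity as a zero of $\det\mathsf M(\cdot,V)$. It equals the sum of the orders of contact of the branches with $E_*$. Dirac momenta have order 2, and $V$ is regular exactly when all folds have order 1.

By Rouché's theorem, no fold appears near a Dirac momentum, and the largest order $p(V)$ of a fold is upper semicontinuous. (Put $p=0$ if there are no folds.) This proves openness.

**Reduction to a persistent irregular fold.** Suppose $p\ge2$ on a nonempty open set. An upper semicontinuous function with values in $\mathbb N$ is constant on a nonempty open subset. Apply this first to $p$, and then to the number of folds of order $p$.

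On a smaller connected open set, one such fold $\tau(V)$ then persists without splitting, and it is analytic in $V$. Shrinking again makes its multiplicity $n$ constant. After choosing a base point in this set, we have
$$\mathsf M(\tau(V),V)=0\quad\text{for all nearby }V.\tag{7.1}$$

Let $\xi$ be the two-dimensional quasimomentum of this fold. We choose the base point and a real symmetric matrix $\Theta\neq0$ as follows.

- If $\tau(V)$ is constant, take $\Theta=I$.
- Otherwise, choose the base point so that $\xi$ has trivial stabilizer in $C_6$. This excludes only finitely many values of $\tau$. Choose $\Theta$ with $\operatorname{tr}(\Theta\,\partial_\tau\mathsf M)=0$. This is possible because either $n\ge2$ or $\partial_\tau\mathsf M=0$.

Let $u_1,\dots,u_n$ be the $\mathcal P$-invariant Bloch waves at $\xi$. Let $G_\xi$ and $G_K$ be the reduced resolvents at energy $E_*$. Replace $V$ by $V+\varepsilon U$ in (7.1), where $U$ is a honeycomb potential with $d\tau(U)=0$, and take the trace against $\Theta$. The motion of $\tau$ contributes $O(\varepsilon^3)$. The coefficient of $\varepsilon^2$ gives
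$$\mathsf B(U):=\sum_{i,k}\Theta_{ik}\langle Uu_i,G_\xi Uu_k\rangle_Y-\frac{\operatorname{tr}\Theta}2\sum_{l=1}^2\langle U\phi_l,G_KU\phi_l\rangle_Y=0 .$$
The quadratic form $\mathsf B$ thus vanishes on a subspace of codimension at most one. It has rank at most 2.

**The singularity of the kernel.** Take a small disc $\mathbb B$ whose images under $C_6\ltimes\Lambda$ have disjoint closures. Restrict $\mathsf B$ to the symmetrizations of real functions in $C_c^\infty(\mathbb B)$. Let $G_{\mathbb B}$ be the Dirichlet Green function of $H_0-E_*$ in $\mathbb B$.

For $g,h\in C_6$, the kernels $G_\xi(gx,hy)$ and $G_K(gx,hy)$ are smooth on $\mathbb B\times\mathbb B$ if $g\ne h$. If $g=h$, they differ from $G_{\mathbb B}(x,y)$ by smooth functions. Both facts follow from elliptic regularity in $(x,y)$. Hence the kernel of $\mathsf B$ is $FG_{\mathbb B}$ plus a smooth function, where
$$F(x,y)=\sum_{g\in C_6}\Big(\sum_{i,k}\Theta_{ik}\overline{u_i(gx)}u_k(gy)-\frac{\operatorname{tr}\Theta}2\sum_l\overline{\phi_l(gx)}\phi_l(gy)\Big).$$
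The function $F$ is real and symmetric, because the terms for $g$ and $-g$ are complex conjugates.

The operator of $\mathsf B$ is symmetric, has finite rank, and maps test functions to smooth functions. Its kernel is therefore smooth, and so is $FG_{\mathbb B}$.

On the other hand, $G_{\mathbb B}(x,y)=-\frac1{2\pi}\log|x-y|+O(1)$ near the diagonal. If $F(\cdot,y)$ had finite order of vanishing $k\ge0$ at $y$, then $FG_{\mathbb B}$ would behave along some ray like a nonzero multiple of $|x-y|^k\log|x-y|$. No smooth function does this.

So $F(\cdot,y)$ vanishes to infinite order at $y$, for each $y\in\mathbb B$. Since $F$ solves $(H_0-E_*)F=0$ in each variable, strong unique continuation gives $F\equiv0$.

Bloch waves with different quasimomenta are independent, and $g\xi\ne\pm K$. The part of $F$ involving the $\phi_l$ thus vanishes by itself. Setting $x=y$ gives $\operatorname{tr}\Theta=0$, which excludes the first case. In the second case the six quasimomenta $g\xi$ are distinct, which forces $\Theta=0$. This contradiction proves density. ∎

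### 7.2 Part (b)

Let $\mathbb S$ be the unit sphere of $\mathcal E$. It has real dimension $2d-1$, and its compactness gives openness.

Choose $N=4d-1$ disjoint open intervals $I_k\subset(0,\frac12)$. Any smooth real $\ell_1$-periodic function supported in $\{t\in I_k\}$ extends to an odd $\Lambda$-periodic potential. By unique continuation, $\bar fg$ is not identically zero in any of these strips when $f,g\in\mathbb S$.

By compactness, there is a finite-dimensional space $\mathcal W_k$ of such potentials on which $W'\mapsto\int_{t\in I_k}W'\bar fg$ is nonzero for every $f,g\in\mathbb S$. Put $\mathcal W=\bigoplus_k\mathcal W_k$. The real algebraic set
$$\Big\{(W',f,g)\in\mathcal W\times\mathbb S^2:\ \int_{t\in I_k}(W+W')\bar fg=0\ \text{ for all }k\Big\}$$
has dimension at most $\dim\mathcal W-N+4d-2$, which is less than $\dim\mathcal W$. So $W+W'$ satisfies (C) for almost every $W'\in\mathcal W$. ∎

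### 7.3 Part (c)

At $\varepsilon=0$, the slice meets the circle $|\xi|=|K|$ only at the three rotations $K_i$ of $K$ by multiples of $2\pi/3$. One of them is orthogonal to $\nabla t$. The numbers $2K_i\cdot\nabla t$ are therefore $b,0,-b$ for some $b\neq0$.

By [FW], the Dirac energy is $|K|^2+\varepsilon(V_{00}-V_{11})+O(\varepsilon^2)$, where $V_{00}$ is the mean of $V$. Put $\lambda=\tau-\tau_*$ and $\mu=|\nabla t|^2$. The Schur complement on the three plane waves is
$$\operatorname{diag}(b\lambda,0,-b\lambda)+\mu\lambda^2I+\varepsilon V_{11}\mathbf 1\mathbf 1^{\top}+O(\varepsilon^2),\qquad \mathbf 1=(1,1,1)^\top .$$
Its determinant is analytic, and it is divisible by $\lambda^2$ because of the Dirac point. It equals
$$-b^2\lambda^2\big(\mu\lambda^2+\varepsilon V_{11}+O(\lambda^4+|\varepsilon|\lambda^2+\varepsilon^2)\big).$$
For small $\varepsilon$ with $\varepsilon V_{11}<0$, there are thus exactly two further zeros, at $\lambda\sim\pm\sqrt{-\varepsilon V_{11}/\mu}$. Both are real and simple. ∎
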